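\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{que}{Question}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\nt}[1]{\|#1\|_{\T^2}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}

\begin{document}
\title[Rigid and mixing pseudo-rotations on $\T^2$]{Rigidity and mixing of pseudo-rotations on the two-torus beyond bounded mean motion}
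\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a $C^r$ conservative irrational pseudo-rotation of $\T^2$, $r\geq 2$, with a non-Brjuno rotation vector is $C^{r-1}$-rigid whenever its deviation from the mean motion is $O(n^\delta)$ for some $\delta<1$. We also obtain $C^0$-rigidity for H\"older maps, and we allow any prescribed sublinear deviation for a residual set of rotation vectors. This extends theorems of Wang and Zhang ($\delta=0$) and of Chang, Wang and Zhou ($\delta<1/2$), and weakens their arithmetic conditions.

We then show that the range $\delta<1$ is optimal. We construct $C^\infty$ conservative pseudo-rotations of $\T^2$ which are minimal, uniquely ergodic and mixing, and whose rotation vectors are approximated by rational vectors as fast as one wishes.
\end{abstract}
\maketitle

\section{Introduction}

By Denjoy's theorem, a $C^2$ circle diffeomorphism without periodic points is topologically conjugate to a rotation, so some of its iterates are uniformly close to the identity. On surfaces, linearization fails even for smooth conservative maps, as D.~Anosov and A.~Katok showed \cite{AK}. The return of the iterates to the identity is a more robust property. A map $f$ is called \emph{$C^k$-rigid} if $f^{n_j}\to\Id$ in the $C^k$ topology for some sequence $n_j\to\infty$. B.~Bramham \cite{Br} proved $C^0$-rigidity for smooth pseudo-rotations of the disc with sufficiently Liouvillean rotation number. A.~Avila, B.~Fayad, P.~Le Calvez, D.~Xu and Z.~Zhang \cite{A} proved $C^{r-1}$-rigidity for $C^r$ pseudo-rotations of the disc, $r\geq2$, with non-Brjuno rotation number.

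This paper concerns the torus $\T^2=\R^2/\Z^2$, with its Lebesgue measure $\lambda$. Let $f$ be a homeomorphism of $\T^2$ isotopic to the identity and let $\tilde f$ be a lift of $f$ to $\R^2$. We call $f$ a \emph{pseudo-rotation} if the rotation set of $\tilde f$ (see \cite{MZ}) consists of one vector $\omega=\rho(\tilde f)$. Equivalently, $(\tilde f^n(z)-z)/n\to\omega$ uniformly in $z$. The vector $\omega$ is \emph{irrational} if $\omega\notin\Q^2$. It is \emph{totally irrational} if $\langle w,\omega\rangle\notin\Q$ for all $w\in\Z^2\setminus\{0\}$, and \emph{semi-irrational} if it is irrational but not totally irrational. In the last case there is a primitive vector $w_\omega\in\Z^2$, unique up to sign, with $\langle w_\omega,\omega\rangle\in\Q$. We write $\nt{v}$ for the Euclidean distance from $v$ to $\Z^2$.

On the torus, lifted orbits may drift far from their mean motion. We measure this as follows.

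\begin{defn}\label{def:dev}
For a pseudo-rotation $f$ with $\rho(\tilde f)=\omega$, for $T\geq0$ and $w\in\Z^2$, set
\[
\Delta_f(T)=\max_{0\leq n\leq T}\sup_{z}\norm{\tilde f^n(z)-z-n\omega},\qquad
\Delta^w_f(T)=\max_{0\leq n\leq T}\sup_{z}|\langle\tilde f^n(z)-z-n\omega,w\rangle|.
\]
We put $\Delta_f^*=\Delta_f$ if $\omega$ is totally irrational, and $\Delta_f^*=\Delta_f^{w_\omega}$ if $\omega$ is semi-irrational.
\end{defn}

Every pseudo-rotation satisfies $\Delta_f(T)=o(T)$. One says that $f$ has \emph{bounded mean motion} if $\Delta_f$ is bounded. T.~J\"ager \cite{J} showed that a conservative totally irrational pseudo-rotation with this property is semi-conjugate to a translation.

J.~Wang and Z.~Zhang \cite[Theorems 1 and 2]{WZ} proved rigidity for conservative irrational pseudo-rotations of $\T^2$ with bounded $\Delta_f^*$. They obtained $C^0$-rigidity for $a$-H\"older maps when $\liminf n^{-1}a^n\ln\nt{n\omega}=-\infty$. They obtained $C^{r-1}$-rigidity for $C^r$ maps when $\omega$ is \emph{super-Liouvillean}, that is,
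\begin{equation}\label{eq:SL}
\liminf_{n\to\infty}n^{-1}\ln\nt{n\omega}=-\infty,
\end{equation}
and also when $\omega$ is semi-irrational of strong non-Brjuno type (see Remark \ref{rem:snb}). Recently Y.~Chang, J.~Wang and J.~Zhou \cite{CWZ} extended the H\"older statement and the strong non-Brjuno statement to maps with $\Delta_f(T)=O(T^\delta)$, $\delta<1/2$. They reach all $\delta<1$ for skew products over a circle rotation, and they point out that their method does not handle a bound in a single direction.

Our first two results cover all $\delta<1$ for general pseudo-rotations. In the semi-irrational case they need a bound in one direction only.

\begin{thm}\label{thm:holder}
Let $f$ be an area-preserving pseudo-rotation of $\T^2$ with irrational rotation vector $\omega$, such that $\Delta_f^*(T)=O(T^\delta)$ for some $\delta\in[0,1)$. Assume that $f$ is H\"older with exponent $a\in(0,1]$, and that
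\begin{equation}\label{eq:holderarith}
\liminf_{n\to\infty}\frac{a^n\ln\nt{n\omega}}{1+a+\dots+a^{n-1}}=-\infty .
\end{equation}
Then $f$ is $C^0$-rigid.
\end{thm}

Let $\ln^*n$ be the number of times one has to apply $\ln$ to $n$ in order to reach a value $\leq1$.

\begin{thm}\label{thm:smooth}
Let $f$ be a $C^r$ area-preserving pseudo-rotation of $\T^2$, $r\in\N_{\geq2}$ (resp. $r=\infty$), with irrational rotation vector $\omega$, such that $\Delta_f^*(T)=O(T^\delta)$ for some $\delta\in[0,1)$. Assume that for some $B>0$,
\begin{equation}\label{eq:star}
\nt{n\omega}\leq\exp\left(-\frac{n}{(\ln^*n)^B}\right)\quad\text{for infinitely many }n.
\end{equation}
Then $f$ is $C^{r-1}$-rigid (resp. $C^\infty$-rigid).
\end{thm}

Condition \eqref{eq:star} holds for super-Liouvillean vectors, for semi-irrational vectors of strong non-Brjuno type, and for all vectors whose Brjuno sum of best simultaneous approximations diverges (Section \ref{sec:arith}). So for totally irrational vectors, Theorem \ref{thm:smooth} goes beyond \cite{WZ} even under bounded mean motion.

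If one only asks for a generic rotation vector, the power $T^\delta$ can be replaced by any sublinear function.

\begin{thm}\label{thm:sublinear}
Let $\Theta:[1,\infty)\to[1,\infty)$ satisfy $\Theta(T)=o(T)$. There exists $\vartheta:\N\to(0,\infty)$ with the following property. Let $\omega$ be an irrational vector such that
\begin{equation}\label{eq:theta}
\nt{n\omega}<\vartheta(n)\quad\text{for infinitely many }n,
\end{equation}
and let $f$ be an area-preserving pseudo-rotation with rotation vector $\omega$ and $\Delta_f^*=O(\Theta)$. If $f$ is H\"older, then it is $C^0$-rigid. If $f$ is $C^r$, $r\in\N_{\geq 2}$ (resp. $r=\infty$), then it is $C^{r-1}$-rigid (resp. $C^\infty$-rigid).
\end{thm}

For every positive $\vartheta$, the vectors satisfying \eqref{eq:theta} form a dense $G_\delta$ subset of $\R^2$.

These three theorems rest on Proposition \ref{prop:disc}, which bounds the area of a free disc for an arbitrary conservative pseudo-rotation and is sharp up to a constant factor. As in \cite{A,WZ,CWZ}, the proof combines Franks' Lemma with Kac's Lemma. The additional observation is that the return vectors of a free disc lie in a half-plane. This confines a typical sequence of $m$ returns to a strip, where it must travel a distance of order $m$ rather than $\sqrt m$.

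Since the deviation of a pseudo-rotation is always sublinear, one may hope that for smooth maps with a sufficiently Liouvillean rotation vector no hypothesis on $\Delta_f$ is needed. This would be the exact analogue of the results on the disc. Our last theorem shows that it is false.

\begin{thm}\label{thm:mixing}
Let $\vartheta:\N\to(0,\infty)$ be any function. Every $C^\infty$ neighbourhood of a translation of $\T^2$ contains a $C^\infty$ area-preserving diffeomorphism $f$ such that:
\begin{enumerate}
\item $f$ is minimal, uniquely ergodic, and mixing with respect to $\lambda$;
\item $f$ is a pseudo-rotation whose rotation vector is totally irrational and satisfies \eqref{eq:theta}.
\end{enumerate}
The same holds with ``semi-irrational'' in place of ``totally irrational''.
\end{thm}

A mixing map is not $C^0$-rigid. Hence Theorems \ref{thm:holder} and \ref{thm:smooth} fail for $\delta=1$, even for $C^\infty$ maps and even under any stronger Liouville condition. Likewise, $\vartheta$ in Theorem \ref{thm:sublinear} cannot be chosen independently of $\Theta$.

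Non-rigid examples were known in low regularity. There are H\"older skew products on $\T^2$ (see the discussion in \cite{CWZ}), and $C^1$ and $C^{1,\beta}$ pseudo-rotations of the disc with Brjuno rotation numbers \cite{LWY}. In the smooth category, A.~Kochergin \cite{Ko} found mixing flows on $\T^2$, which have fixed points, and Fayad \cite{Fa} found minimal mixing flows on $\T^3$. A.~Kocsard and A.~Koropecki \cite{KK} obtained minimal diffeomorphisms of $\T^2$ with a topological mixing-like property. We know of no earlier example of a smooth minimal diffeomorphism of $\T^2$ that is mixing with respect to area.

Our construction uses successive conjugations as in \cite{AK}, but the approximating maps are conjugate to shears instead of periodic translations. Obtaining mixing by stretching in different directions on overlapping ranges of time is an idea from \cite{Fa}. We also use the fact that a slow drift lets a small perturbation change a return map by a definite amount; this principle appears in \cite{BGH}. Finally, Avila announced in 2014 a smooth minimal diffeomorphism of $\T^2$ whose rotation set is a segment of irrational slope (see \cite{KPS}). Our approximating maps also have segments as rotation sets, but we have not seen that construction and cannot compare the two.

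\subsection{{\sc Open problems}}
The rotation vectors produced by Theorem \ref{thm:mixing} are dense, but we do not claim that they form a residual set. Our results therefore leave the following question open.

\begin{que}
Is there a residual set of vectors $\omega$ for which every $C^\infty$ conservative pseudo-rotation with rotation vector $\omega$ is $C^0$-rigid?
\end{que}

The construction uses functions that vanish on intervals, which suggests a second question.

\begin{que}
Is there a real-analytic conservative mixing pseudo-rotation of $\T^2$?
\end{que}

We also do not decide whether bounded mean motion implies rigidity for smooth maps when \eqref{eq:star} fails; see \cite[Question 2]{WZ}.

\smallskip
Section \ref{sec:pre} collects the known results we need and some arithmetic. Section \ref{sec:disc} contains the estimate on free discs. Theorems \ref{thm:holder}, \ref{thm:smooth} and \ref{thm:sublinear} are proved in Section \ref{sec:rigid}. Theorem \ref{thm:mixing} is proved in Section \ref{sec:mixing}, which can be read independently.

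\section{Preliminaries}\label{sec:pre}

We write $T_v$ for the translation by $v$, $e(x)=e^{2\pi ix}$, and $\mu(F)=\int F\,d\mu$.

\subsection{Franks' Lemma}
We use the following result from \cite{F1}.

\begin{prop}[Franks]\label{prop:franks}
Let $\tilde g$ be an orientation preserving homeomorphism of $\R^2$. Let $b_0,\dots,b_s$, $s\geq1$, be open topological discs, any two of which are equal or disjoint, with $b_s=b_0$. Assume that for each $i<s$ we have $\tilde g(b_i)\cap b_i=\emptyset$ and $\tilde g^{m_i}(b_i)\cap b_{i+1}\neq\emptyset$ for some $m_i\geq1$. Then $\tilde g$ has a fixed point.
\end{prop}

\subsection{Growth of derivatives}
The next statement is \cite[Theorem C]{A}, applied to a single map.

\begin{prop}[Avila, Fayad, Le Calvez, Xu, Zhang]\label{prop:gap}
Let $f$ be a $C^2$ area-preserving diffeomorphism of $\T^2$ with no hyperbolic periodic point. There exist $\theta\in(0,1)$ and an integer $H\geq3$ such that, for every sequence of integers with $Q_0\geq H$ and $Q_n\geq H^{Q_{n-1}}$, we have $\ln\norm{Df^{Q_n}}\leq\theta^nQ_n$ for all $n\geq0$.
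\end{prop}

For a $C^r$ diffeomorphism $f$ and $1\leq s\leq r$, set $M_s(q)=1+\max_{0\leq m\leq q}\norm{Df^m}_{C^{s-1}}$.

\begin{lem}\label{lem:growth}
Let $f$ be a $C^r$ diffeomorphism of $\T^2$, $2\leq r<\infty$. Then $\ln M_r(q)=O(q)$. If $f$ preserves area and has no periodic point, then $\ln M_r(q)=o\big(q/(\ln^*q)^B\big)$ for every $B>0$.
\end{lem}

\begin{proof}
For $2\leq s\leq r$ and $m<q$, the chain rule gives $D^sf^{m+1}=(Df\circ f^m)D^sf^m+R_m$ with $\norm{R_m}\leq CM_{s-1}(q)^s$. Hence $D^sf^m=\sum_{i<m}(Df^{m-1-i}\circ f^{i+1})R_i$, and $M_s(q)\leq C'qM_{s-1}(q)^{s+1}$. Thus $\ln M_r(q)=O(\ln q+\ln M_1(q))$. It suffices to treat $M_1$, and the first claim follows.

For the second claim, take $\theta,H$ from Proposition \ref{prop:gap}, and set $t_0=H$, $t_{n+1}=H^{t_n}$. For large $q$, define $n$ by $t_{n+1}\leq q<t_{n+2}$. If $t_n\leq m\leq q$, we apply Proposition \ref{prop:gap} to a sequence starting with $t_0,\dots,t_{n-1},m$ and get $\ln\norm{Df^m}\leq\theta^nq$. If $m<t_n$, then $\ln\norm{Df^m}=O(t_n)=O(\ln q)$. Finally, $\ln\ln t_{i+1}\leq t_i$ for all $i$, so $\ln^*q\leq2n+O(1)$. Therefore $\theta^n(\ln^*q)^B\to0$.
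\end{proof}

\subsection{Non-Brjuno vectors}\label{sec:arith}
Let $\omega\in\R^d\setminus\Q^d$, $d\in\{1,2\}$, and put $u(q)=-\ln\norm{q\omega}_{\T^d}$. An integer $q\geq1$ is a \emph{best denominator} if $u(q)>u(q')$ for all $1\leq q'<q$. We call $\omega$ \emph{non-Brjuno} if $\sum u(q)/q=\infty$, where the sum runs over the best denominators. For $d=1$ this is the classical notion. The following lemma adapts \cite[Lemma 3.2]{A}.

\begin{lem}\label{lem:brjuno}
If $\omega$ is non-Brjuno, then $u(q)\geq q/(\ln^*q)^2$ for infinitely many $q$.
\end{lem}

\begin{proof}
Let $q$ be a best denominator and $\varrho=\norm{q\omega}_{\T^d}$. For each best denominator $q'\in[q,2q)$, consider a shortest vector of $q'\omega+\Z^d$. These vectors have length at most $\varrho$. They are $\varrho$-separated, because two such denominators differ by less than $q$. So every dyadic interval contains a bounded number of best denominators. In particular, those with $u(q)<\sqrt q$ make a finite contribution to the sum.

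Let $Q_1<Q_2<\cdots$ be the remaining ones. If $q<q'$ are best denominators, the corresponding rational vectors $p/q$ and $p'/q'$ are distinct. Thus $1/(qq')\leq\norm{p/q-p'/q'}\leq2e^{-u(q)}/q$. It follows that $Q_{i+1}\geq\frac12e^{\sqrt{Q_i}}$. Hence $Q_{i+2}\geq e^{Q_i}$ for large $i$, and $\ln^*Q_i\geq i/2-O(1)$. If the conclusion failed, we would have $u(Q_i)/Q_i=O(i^{-2})$, and the sum would converge.
\end{proof}

\begin{rem}\label{rem:snb}
A semi-irrational vector $\omega$ of strong non-Brjuno type in the sense of \cite{WZ} satisfies $LA\omega\equiv(\alpha,0)\bmod\Z^2$ for some integer $L\geq1$, some $A\in\mathrm{SL}(2,\Z)$ and some non-Brjuno number $\alpha$. Then $\nt{qL\omega}\leq\norm{A^{-1}}\norm{q\alpha}_\T$. Lemma \ref{lem:brjuno}, applied to $\alpha$, gives \eqref{eq:star} with $B=3$.
\end{rem}

\section{Estimate on the free discs of a conservative pseudo-rotation}\label{sec:disc}

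\begin{prop}\label{prop:disc}
Let $g$ be an area-preserving pseudo-rotation of $\T^2$, with a lift $\tilde g$ such that $\rho(\tilde g)=\eps\neq0$. Let $D\subset\T^2$ be an open topological disc whose lifts have diameter at most $1$, and such that $g(D)\cap D=\emptyset$. Then
\begin{equation}\label{eq:disc1}
\lambda(D)\leq30\,\norm\eps\,\big(1+\Delta_g(1/\norm\eps)\big).
\end{equation}
If $w\in\Z^2$ is a primitive vector orthogonal to $\eps$, then also
\begin{equation}\label{eq:disc2}
\lambda(D)\leq18\,\norm\eps\,\big(\norm w+\Delta^w_g(1/\norm\eps)\big).
\end{equation}
\end{prop}

\begin{proof}
Fix a lift $\widetilde D$ of $D$, and set
\[
S=\{k\in\Z^2\mid\tilde g^n(\widetilde D)\cap(\widetilde D+k)\neq\emptyset\text{ for some }n\geq1\}.
\]
As in \cite{F2}, we observe that
\begin{equation}\label{eq:nosum}
\text{no non-empty finite sum of elements of $S$ is zero.}
\end{equation}
Indeed, the translates of $\widetilde D$ by the partial sums would satisfy the hypotheses of Proposition \ref{prop:franks}, whereas $\tilde g$ has no fixed point since $\eps\neq0$.

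If $0$ were a convex combination of points of $S\subset\Z^2$, it would be one with rational coefficients, contradicting \eqref{eq:nosum}. So $0$ is not in the convex hull of $S$, and there is a linear form $\ell$ of norm $1$ with $\ell\geq0$ on $S$.

For almost every $z\in D$, let $\tilde z\in\widetilde D$ be its lift and let $0=n_0(z)<n_1(z)<\cdots$ be its successive return times to $D$. Define $k_i(z)\in\Z^2$ by $\tilde g^{n_i(z)}(\tilde z)\in\widetilde D+k_i(z)$. Then $n_i$ and $k_i$ are the Birkhoff sums of $n_1$ and $k_1$ under the first return map, which preserves $\lambda|_D$. Moreover $k_{i+1}-k_i\in S$. Hence the vectors $k_0=0,k_1,k_2,\dots$ are pairwise distinct, and $\ell(k_i)$ is non-decreasing in $i$. We also have
\begin{equation}\label{eq:kn}
\norm{k_i-n_i\eps}\leq\Delta_g(n_i)+1,\qquad|\langle k_i-n_i\eps,w\rangle|\leq\Delta_g^w(n_i)+\norm w\quad(w\in\Z^2).
\end{equation}

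Kac's Lemma gives $\int_Dn_1\,d\lambda\leq1$. By \eqref{eq:kn}, $k_1$ is integrable and $k_i/n_i\to\eps$. Birkhoff's theorem then yields
\begin{equation}\label{eq:mean}
\int_Dk_1\,d\lambda=\Big(\int_Dn_1\,d\lambda\Big)\,\eps .
\end{equation}
In particular $\sigma:=\ell(\eps)/\norm\eps$ belongs to $[0,1]$.

Let $m=\lfloor\lambda(D)/(3\norm\eps)\rfloor$. The non-negative functions $n_m$ and $\ell(k_m)$ have integrals at most $m$ and $m\norm\eps\sigma$ respectively. By Markov's inequality, each of the sets $\{n_m>1/\norm\eps\}$ and $\{\ell(k_m)>\sigma\}$ has measure at most $m\norm\eps\leq\lambda(D)/3$. (The second set is null if $\sigma=0$.) We fix a point $z$ outside both. It provides $m+1$ distinct lattice points $k_0,\dots,k_m$ with
\begin{equation}\label{eq:strip}
0\leq\ell(k_i)\leq\sigma\leq1,\qquad n_i\leq1/\norm\eps\qquad(0\leq i\leq m).
\end{equation}
Since $\lambda(D)<3\norm\eps(m+1)$, it remains to count these points.

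By \eqref{eq:kn} and \eqref{eq:strip}, $\norm{k_i}\leq R:=\Delta_g(1/\norm\eps)+2$. One coefficient of $\ell$, say the first, has modulus at least $1/\sqrt2$. So the strip $\{0\leq\ell\leq1\}$ contains at most two lattice points on each horizontal line. Thus $m+1\leq2(2R+1)=4\Delta_g(1/\norm\eps)+10$, which gives \eqref{eq:disc1}.

Now let $w$ be primitive and orthogonal to $\eps$. Let $v\in\Z^2$ be the primitive vector that is a positive multiple of $\eps$. Then $\ell(v)=\norm v\sigma\geq\sigma$. Suppose first that $\sigma>0$. Each set $\{k\in\Z^2\mid\langle k,w\rangle=b\}$, $b\in\Z$, is a translate of $\Z v$, so it contains at most two of the $k_i$. By \eqref{eq:kn}, only the values $|b|\leq\Delta_g^w(1/\norm\eps)+\norm w$ occur. Thus $m+1\leq4\Delta_g^w(1/\norm\eps)+6\norm w$, which gives \eqref{eq:disc2}.

Suppose finally that $\sigma=0$. By \eqref{eq:mean}, $\ell(k_1)=0$ almost everywhere, so $k_1\in\Z v$ almost everywhere. By \eqref{eq:nosum}, the elements of $S\cap\Z v$ are non-zero and all point in the same direction. Therefore $\lambda(D)\leq\norm{\int_Dk_1\,d\lambda}\leq\norm\eps$.
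\end{proof}

\begin{rem}
The estimate is sharp up to the constant. Let $0<\beta\leq t\leq1/2$ with $\beta$ irrational, and let $g(x,y)=(x+t\sin2\pi y,\,y+\beta)$. Then $\eps=(0,\beta)$ and $\Delta_g\leq t/(2\beta)$, so the right hand side of \eqref{eq:disc1} is at most $45t$. The rectangle $(0,\frac t2)\times(\frac1{12},\frac5{12})$ is disjoint from its image and has area $t/6$.
\end{rem}

\begin{cor}\label{cor:disp}
Let $f$ be an area-preserving pseudo-rotation with irrational rotation vector $\omega$. There are constants $c,C>0$ with the following property. For $q\geq1$, put
\[
A_q=C\,\nt{q\omega}\,\big(1+\Delta_f^*(q/\nt{q\omega})\big).
\]
If $A_q<c$, then
\[
d_{C^0}(f^q,\Id)\leq A_q^{1/2}+\sup\{d(f^q(z),f^q(z'))\mid d(z,z')\leq A_q^{1/2}\}.
\]
\end{cor}

\begin{proof}
The map $g=f^q$ has a lift with rotation vector $\eps\in q\omega+\Z^2$ of norm $\nt{q\omega}>0$. We have $\Delta_g(T)\leq\Delta_f(qT)$ and $\Delta^w_g(T)\leq\Delta^w_f(qT)$. If $\omega$ is semi-irrational, then $\langle w_\omega,\eps\rangle\in\frac1L\Z$ for an integer $L$ independent of $q$. So $\eps$ is orthogonal to $w_\omega$ provided $c$ is small. In both cases, for suitable $C$ and $c<1/4$, Proposition \ref{prop:disc} shows that the round disc of radius $A_q^{1/2}$ centred at any point $z$ meets its image under $f^q$. Thus there is $z'$ such that both $z'$ and $f^q(z')$ lie in this disc, and the inequality follows.
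\end{proof}

\section{Proofs of Theorems \ref{thm:holder}, \ref{thm:smooth} and \ref{thm:sublinear}}\label{sec:rigid}

The passage from Corollary \ref{cor:disp} to rigidity follows \cite{A,WZ}. Write $u(q)=-\ln\nt{q\omega}$. If $\Delta_f^*(T)=O(T^\delta)$, then
\begin{equation}\label{eq:Aq}
A_q=O\big(q^\delta e^{-(1-\delta)u(q)}\big).
\end{equation}
Suppose that $d(f(z),f(z'))\leq\Lambda d(z,z')^a$ with $\Lambda\geq1$, and put $\sigma_q=1+a+\dots+a^{q-1}$. By induction and Corollary \ref{cor:disp}, when $A_q$ is small,
\begin{equation}\label{eq:C0}
d_{C^0}(f^q,\Id)\leq A_q^{1/2}+\Lambda^{\sigma_q}A_q^{a^q/2}.
\end{equation}
Suppose now that $f$ is $C^r$, $2\leq r<\infty$. If $f^q$ is uniformly close to $\Id$, it has a lift $\Id+\phi$ with $\phi$ periodic and $\norm\phi_{C^0}=d_{C^0}(f^q,\Id)$. The interpolation inequality $\norm\phi_{C^{r-1}}\leq C_r\norm\phi_{C^0}^{1/r}\norm\phi_{C^r}^{1-1/r}$ then gives
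\begin{equation}\label{eq:interp}
d_{C^{r-1}}(f^q,\Id)\leq C'_r\,d_{C^0}(f^q,\Id)^{1/r}M_r(q).
\end{equation}

\subsection{Proof of Theorem \ref{thm:holder}}
By \eqref{eq:holderarith}, $a^qu(q)/\sigma_q\to\infty$ along a sequence of integers $q$. Since $\sigma_q\geq qa^q$, we also have $u(q)/q\to\infty$ along it. So \eqref{eq:Aq} gives $A_q\leq e^{-(1-\delta)u(q)/2}$ for its large terms. The last term of \eqref{eq:C0} is then at most $\exp\big(\sigma_q\ln\Lambda-\frac{1-\delta}4a^qu(q)\big)$. This tends to $0$ because $\sigma_q\geq1$. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
Let $q\to\infty$ through the integers given by \eqref{eq:star}, and first let $r$ be finite. Since $\omega$ is irrational, $f$ has no periodic point. By Lemma \ref{lem:growth}, $\ln M_r(q)=o(u(q))$, and clearly $\ln q=o(u(q))$. Corollary \ref{cor:disp} and \eqref{eq:Aq} give
\[
d_{C^0}(f^q,\Id)\leq M_1(q)A_q^{1/2}\leq\nt{q\omega}^{\frac{1-\delta}2-o(1)} .
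\]
By \eqref{eq:interp}, $d_{C^{r-1}}(f^q,\Id)\leq\nt{q\omega}^{\frac{1-\delta}{2r}-o(1)}\to0$. The sequence of times does not depend on $r$, so the case $r=\infty$ follows. \qed

\subsection{Proof of Theorem \ref{thm:sublinear}}
For fixed $q$, we have $t\,\Theta(q/t)\to0$ as $t\to0$. Choose $\vartheta(q)\in(0,1)$ such that $t\,\Theta(q/t)\leq\exp(-e^{q^2})$ for $0<t<\vartheta(q)$. Along the integers given by \eqref{eq:theta}, we get $A_q=O(\exp(-e^{q^2}))$. Whatever the H\"older exponent, \eqref{eq:C0} gives $d_{C^0}(f^q,\Id)\leq e^{-q^2}$ for all large such $q$. If $f$ is $C^r$, we conclude by \eqref{eq:interp} and the bound $\ln M_r(q)=O(q)$. \qed

\section{Proof of Theorem \ref{thm:mixing}}\label{sec:mixing}

Let $\cD$ be the group of $C^\infty$ area-preserving diffeomorphisms of $\T^2$ isotopic to the identity, with a complete metric inducing the $C^\infty$ topology. The \emph{mean rotation vector}
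\[
\rho_\lambda(f)=\int_{\T^2}(\tilde f-\Id)\,d\lambda\ \bmod\Z^2
\]
depends continuously on $f\in\cD$. Let $h$ be any diffeomorphism preserving $\lambda$, possibly reversing orientation, and let $[h]\in\mathrm{GL}(2,\Z)$ be its linear part. Since a lift of $h$ is the sum of $[h]$ and a periodic map, we have $\rho_\lambda(hfh^{-1})=[h]\rho_\lambda(f)$. For a function $F$ on $\T^2$, we write $\overline F(y)=\int_\T F(x,y)\,dx$.

\subsection{Shears with a plateau}

\begin{defn}\label{def:model}
Let $p\in(0,1/2]$ and $q\in\N$. A \emph{$(p,q)$-profile} is a $\frac1q$-periodic $C^\infty$ function $\psi$ with mean $1$, which vanishes on the \emph{plateau} $P=[0,\frac pq]+\frac1q\Z$ and is positive and real-analytic outside $P$. A \emph{model of size $p$} is a map
\[
g(x,y)=(x+\alpha+m\psi(y),\ y+\beta),
\]
where $\psi$ is a $(p,q)$-profile for some $q$, $\alpha\in\Q$, $m\in\Q\setminus\{0\}$ and $\beta\in\frac1q\Z$.
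\end{defn}

Profiles exist for all $p,q$: on $Y=(\frac pq,\frac1q)$ take a multiple of $\exp\big(-(y-\frac pq)^{-1}(\frac1q-y)^{-1}\big)$. The plateau has measure $p$ in $\T$. A profile is not constant on $Y$, so its level sets and its critical set are discrete in $Y$. We put $\Psi(y)=\int_0^y\psi$, and note that $\Psi(y+\frac1q)=\Psi(y)+\frac1q$. A model has the rational mean rotation vector $(\alpha+m,\beta)$.

The iterates of a model stretch most small sets along the horizontal circles. We will add a slow vertical drift, which joins these circles into long, well distributed closed curves. On its own, the drift would undo the stretching after each of its periods and so create rigidity times. To prevent this, we make the time needed to cross the plateau depend on the curve. The result is again a model in new coordinates, and the process can be repeated.

The next lemma expresses the stretching.

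\begin{lem}\label{lem:osc}
Let $\psi$ be a $(p,q)$-profile, let $A,B$ be smooth functions on $\R$ with compact support in $Y$, and let $j,l\in\Z$ with $j\neq0$. Set
\[
\Gamma(N,s)=\int_\R A(\xi+s)B(\xi)\,e\big(N(j\Psi(\xi+s)+l\Psi(\xi))\big)\,d\xi .
\]
For every $\eta>0$ there is $M$ such that $|\Gamma(N,s)|\leq\eta$ whenever $N\geq M$ and $N|s|\geq M$.
\end{lem}

\begin{proof}
We have $\Gamma(N,s)=0$ for $|s|\geq1/q$. So it suffices to show that $\Gamma(N_\nu,s_\nu)\to0$ when $N_\nu\to\infty$, $N_\nu|s_\nu|\to\infty$ and $s_\nu\to s\in\R$. The amplitudes $a_\nu(\xi)=A(\xi+s_\nu)B(\xi)$ converge in $C^1$ to a function $a$ supported in $Y_s=Y\cap(Y-s)$. We may assume that $Y_s\neq\emptyset$. We claim that the phase can be written as $\Lambda_\nu\chi_\nu$, where $|\Lambda_\nu|\to\infty$, $\chi_\nu\to\chi$ in $C^2$ on bounded intervals, and $\chi'$ is analytic and not identically zero on $Y_s$.

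If $s\neq0$ or $j+l\neq0$, take $\Lambda_\nu=N_\nu$, so that $\chi'(\xi)=j\psi(\xi+s)+l\psi(\xi)$. For $s=0$ this is $(j+l)\psi\not\equiv0$. For $s\neq0$, one endpoint $\xi$ of $Y_s$ satisfies $\xi\in\partial Y$ and $\xi+s\in Y$, and there $\chi'(\xi)=j\psi(\xi+s)\neq0$. If $s=0$ and $j+l=0$, take $\Lambda_\nu=N_\nu s_\nu$. Then $\chi_\nu$ is a difference quotient of $j\Psi$, and $\chi'=j\psi'\not\equiv0$. This proves the claim.

Thus $\chi'\neq0$ almost everywhere on $Y_s$. Choose a smooth function $0\leq\zeta\leq1$, compactly supported in $Y_s\cap\{\chi'\neq0\}$, with $\int|a|(1-\zeta)$ as small as we wish. One integration by parts gives $\int a_\nu\zeta\,e(\Lambda_\nu\chi_\nu)=O(|\Lambda_\nu|^{-1})$, and the lemma follows.
\end{proof}

\subsection{The inductive step}

\begin{prop}\label{prop:step}
Let $g$ be a model of size $p$, with data $q,\psi,\alpha,m,\beta$. Let $b\in\Q$, and let $\cF$ be a finite set of continuous real functions on $\T^2$ bounded by $1$. There exist an integer $n_0$ and, for every large $N\in q\N$, a model $g'_N$ of size $p/2$ and a $C^\infty$ diffeomorphism $h_N$ preserving $\lambda$, such that
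\[
\hat g_N:=h_Ng_N'h_N^{-1}\longrightarrow g\quad\text{in }\cD\text{ as }N\to\infty,
\]
and such that for all large $N$ and all $F,G\in\cF$ the following holds:
\begin{enumerate}
\item $[h_N](1,0)=(N,1)$, and $\rho_\lambda(\hat g_N)=\rho_\lambda(g)+\eps\,(b,1)$, where $\eps=m/(N-b)$;
\item $\sup|\overline{F\circ h_N}-\lambda(F)|\leq4p$;
\item $|\mu(F)-\lambda(F)|\leq4p$ for every $\hat g_N$-invariant probability measure $\mu$;
\item $\big|\int(F\circ\hat g_N^n)\,G\,d\lambda\big|\leq\sup|\overline F|+6\sqrt p$ for every $n\geq n_0$.
\end{enumerate}
\end{prop}

The essential point is that $n_0$ does not depend on $N$.

\begin{proof}
\emph{Construction.} Choose $Q\in\N$ with $Q\alpha\in\Z$, and a $(p/2,Q)$-profile $\psi_1$. Let $\gamma$ be a $\frac1Q$-periodic function with $\gamma'=\psi_1-1$. Let $c$ be a smooth $\frac1q$-periodic function with $c'=1$ on a neighbourhood of the closure of $\T\setminus P$; it exists because $P$ has non-empty interior. Fix a rational $\kappa>0$ so small that
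\[
W(J,y):=1+\kappa c'(y)\gamma'(J)\in[1-p,1+p]\quad\text{for all }(J,y)\in\T^2 .
\]
Put $I(J)=J+\kappa\gamma(J)$. Then $I'=1-\kappa+\kappa\psi_1$, and $W(J,y)=I'(J)$ wherever $c'(y)=1$. In particular $\frac12\leq I'\leq\frac32$. Define two maps of $\T^2$ by
\[
U(J,y)=\big(J+\kappa c'(y)\gamma(J),\ y\big),\qquad V(J,y)=\big(y+\kappa c(y)\gamma'(J),\ J\big).
\]
The first component of $U$ has derivative $W>0$ in $J$, and the first component of $V$ has derivative $W$ in $y$. So $U$ and $V$ are diffeomorphisms with Jacobians $W$ and $-W$. Hence $L=UV^{-1}$ preserves $\lambda$. We denote the coordinates on the source of $L$ by $(\theta,J)$. By the periodicity of $c$ and $\gamma$, we have $LT_{(\beta,\alpha)}=T_{(\alpha,\beta)}L$. None of these objects depends on $N$.

For $N\in q\N$ with $N>b$, let $\eps=m/(N-b)$ and
\[
S_N(x,y)=(x+N\Psi(y),\,y),\qquad h_N=S_NL .
\]
The map $S_N$ is a diffeomorphism of $\T^2$ preserving $\lambda$. It commutes with $T_{(\alpha,\beta)}$ because $\Psi(y+\beta)=\Psi(y)+\beta$ and $N\beta\in\Z$. Consider the flow $\phi^t(\theta,J)=(\theta+tI'(J),J)$, and set $g_N'=T_{(\beta,\alpha)}\phi^\eps$. Explicitly,
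\[
g'_N(\theta,J)=\big(\theta+\beta+\eps(1-\kappa)+\eps\kappa\psi_1(J),\ J+\alpha\big).
\]
This is a model of size $p/2$. The translation $T_{(\beta,\alpha)}$ commutes with $\phi^t$, so
\begin{equation}\label{eq:iter}
\hat g_N^n=T_{(\alpha,\beta)}^n\,h_N\phi^{n\eps}h_N^{-1}\qquad(n\in\Z).
\end{equation}
In the coordinates $(J,y)$, the flow $V^{-1}\phi^tV$ is given by
\begin{equation}\label{eq:ode}
\dot J=0,\qquad\dot y=I'(J)/W(J,y).
\end{equation}

\smallskip
\emph{Convergence and item $(1)$.} Let $X$ be the vector field generating $L\phi^tL^{-1}$. It is the image of \eqref{eq:ode} under $U$. On the open set where $c'=1$ identically, we have $\dot y=1$ and $U(J,y)=(I(J),y)$. Hence $X-\partial_y$ is supported in $\T\times\operatorname{int}P$. On each component of that set, $S_N$ is a translation. Therefore the $C^r$ norms of $(S_N)_*(X-\partial_y)$ do not depend on $N$. Since $\eps\to0$ and $\eps N\to m$,
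\[
\eps\,(S_N)_*X=\eps N\psi(y)\,\partial_x+\eps\,\partial_y+\eps\,(S_N)_*(X-\partial_y)\longrightarrow m\psi(y)\,\partial_x
\]
in the $C^\infty$ topology. By \eqref{eq:iter}, $\hat g_N$ is the time-one map of this field followed by $T_{(\alpha,\beta)}$. Thus $\hat g_N\in\cD$ and $\hat g_N\to g$.

The linear part of $h_N$ is $(\theta,J)\mapsto(J+N\theta,\theta)$, and $\rho_\lambda(g'_N)=(\beta+\eps,\alpha)$. So $\rho_\lambda(\hat g_N)=(\alpha+\eps N,\beta+\eps)\bmod\Z^2$. As $\eps N=m+\eps b$, this proves (1).

\smallskip
\emph{Item $(2)$.} For fixed $J$, changing the variable from $\theta$ to $y$ gives
\[
\overline{F\circ h_N}(J)=\int_\T F(S_NU(J,y))\,W(J,y)\,dy .
\]
Replacing $W$ by $1$ and discarding $P$ changes this by at most $2p$. What remains is
\[
\int_{\T\setminus P}F(I(J)+N\Psi(y),y)\,dy .
\]
As $N\to\infty$, this converges to $\int_{\T\setminus P}\overline F\,dy$ uniformly in $J$. Indeed, for trigonometric polynomials this is the Riemann--Lebesgue lemma, because $\Psi'>0$ outside $P$, and the general case follows by uniform approximation. The limit is within $p$ of $\lambda(F)$, so (2) holds for large $N$.

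\smallskip
\emph{Item $(3)$.} Let $\mu_N$ be $\hat g_N$-invariant probability measures and let $\nu_N=(h_N^{-1})_*\mu_N$. Suppose that $\mu_N\to\mu$ and $\nu_N\to\nu$ along a subsequence. It suffices to show that $|\mu(F)-\lambda(F)|<4p$.

The measure $\nu_N$ is invariant under $(g_N')^{qQ}=\phi^{qQ\eps}$, where $0\neq qQ\eps\to0$. Hence $\nu$ is invariant under the whole flow $\phi^t$. As $I'>0$, this means that $\nu=d\theta\otimes\nu'$ for a probability measure $\nu'$ on $\T$. The maps $S_N$ and $U$ preserve the coordinate $y$, so $\mu$ and $(V^{-1})_*\nu$ have the same $y$-marginal. This marginal has density $\int W(J,y)\,d\nu'(J)\in[1-p,1+p]$.

On the other hand, $\mu$ is invariant under $g$, hence under $g^{qQ}(x,y)=(x+qQm\psi(y),y)$. The number $qQm\psi(y)$ is irrational for all but countably many $y\notin P$. So for almost every $y\notin P$, the conditional measure of $\mu$ on $\T\times\{y\}$ is Lebesgue. It follows that
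\[
|\mu(F)-\lambda(F)|\leq p+\mu(\T\times P)+\lambda(\T\times P)\leq p+(1+p)p+p<4p .
\]

\smallskip
\emph{Item $(4)$.} Since $\cF$ is finite, we may fix $F$ and $G$. Choose a finite union $E\subset\T$ of disjoint closed intervals, of measure at least $1-p$, on which $\psi_1'$ does not vanish. This is possible because the plateau of $\psi_1$ has measure $p/2$. The set $E_N=h_N(\T\times E)$ has measure at least $1-p$.

The function $F^\circ=F-\overline F$ has $L^2$ norm at most $1$ on every horizontal circle. Truncating Fourier series in $x$ and smoothing in $y$, we find finite sums
\[
F'=\sum_{j\neq0}A_j(y)e(jx),\qquad G'=\sum_lB_l(y)e(lx),\qquad A_j,B_l\in C_c^\infty(\T\setminus P),
\]
independent of $N$, with $\norm{F'}_{L^2}\leq1$, $\norm{F^\circ-F'}_{L^2}\leq2\sqrt p$ and $\norm{G-G'}_{L^2}\leq2\sqrt p$. We successively replace $F$ by $F^\circ$, restrict the integral to $E_N$, and replace $F^\circ,G$ by $F',G'$. The Cauchy--Schwarz inequality gives
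\begin{equation}\label{eq:reduce}
\Big|\int(F\circ\hat g_N^n)\,G\,d\lambda\Big|\leq\sup|\overline F|+5\sqrt p+|\mathcal C_{N,n}|,\qquad\mathcal C_{N,n}=\int_{E_N}(F'\circ\hat g_N^n)\,G'\,d\lambda .
\end{equation}
It remains to show that $|\mathcal C_{N,n}|\leq\sqrt p$.

Put $t=n\eps$. We parametrize $E_N$ by $S_NU(J,y)$, $(J,y)\in E\times\T$, so that $d\lambda=W\,dJ\,dy$. Let $y_t=y_t(J,y)\in\R$ be the solution of \eqref{eq:ode} starting at $y\in[0,1)$. By \eqref{eq:iter},
\[
\hat g_N^n(S_NU(J,y))=T^n_{(\alpha,\beta)}S_NU(J,y_t).
\]
Since $P+\beta=P$, the integrand of $\mathcal C_{N,n}$ vanishes unless both $y$ and $y_t$ lie outside $P$. In that case $U(J,y)$ and $U(J,y_t)$ both have first coordinate $I(J)$, and $W(J,y)=I'(J)$. Therefore
\begin{equation}\label{eq:modes}
|\mathcal C_{N,n}|\leq\frac32\sum_{j,l}\int_E\Big|\int_0^1A_j(y_t+n\beta)B_l(y)\,e\big(N(j\Psi(y_t)+l\Psi(y))\big)\,dy\Big|\,dJ .
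\end{equation}

Under \eqref{eq:ode}, $y$ increases, it has unit speed outside $P$, and it advances by $1/q$ in time
\[
\tau(J)=\int_0^{1/q}\frac{W(J,y)}{I'(J)}\,dy=\frac1{qI'(J)}\geq\frac2{3q}.
\]
Let $y=\frac iq+\xi$ with $\xi\in Y$ and $0\leq i<q$, and let $k\in\Z$. It follows that $y_t\in\frac{i+k}q+Y$ if and only if $\xi+t-k\tau(J)\in Y$, and that in this case
\[
y_t=\frac{i+k}q+\xi+t-k\tau(J).
\]
Moreover $N\Psi$ is $\frac1q$-periodic modulo $1$. Hence the inner integral in \eqref{eq:modes} is a sum, over $i$ and $k$, of integrals $\Gamma(N,t-k\tau(J))$ as in Lemma \ref{lem:osc}. The amplitudes are the restrictions to $Y$ of the translates of $A_j$ and $B_l$ by elements of $\frac1q\Z$, so only finitely many functions $\Gamma$ occur. Let $\Gamma^*$ be the maximum of their moduli. Then
\begin{equation}\label{eq:gamma}
|\mathcal C_{N,n}|\leq C_1\int_E\sum_{k\in\Z}\Gamma^*(N,t-k\tau(J))\,dJ .
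\end{equation}
Here and below, the constants $C_i$ depend neither on $N$ nor on $n$. The function $\Gamma^*$ is bounded by a constant $C_2$ and vanishes for $|s|\geq1/q$. So for each $J$ at most four terms of the sum are non-zero.

Let $M$ be given by Lemma \ref{lem:osc} for all these functions and for $\eta=\sqrt p/(8C_1)$. Set
\[
n_0=\lceil2M/|m|\rceil .
\]
Take $N$ so large that $N|\eps|\geq|m|/2$ and $M/N<\min(1,1/(3q))$. For $n\geq n_0$ we have $N|t|\geq M$, so the term $k=0$ in \eqref{eq:gamma} is at most $\eta$. All the other terms are at most $\eta$ as well, unless $J$ belongs to
\[
E'=\{J\in E\mid|t-k\tau(J)|<M/N\text{ for some }k\in\Z\setminus\{0\}\}.
\]

We claim that $E'$ has measure at most $C_3M/N$. If $E'\neq\emptyset$, then $|t|\geq1/(3q)$. For $J\in E'$, the number $t/\tau(J)=tqI'(J)$ is within $2qM/N$ of an integer. Its derivative in $J$ is $tq\kappa\psi_1'(J)$. On each interval of $E$, this derivative has constant sign and modulus between $|t|/C_4$ and $C_4|t|$. As $|t|\geq1/(3q)$, at most $C_5|t|$ integers are involved. Each of them contributes a set of length at most $4qC_4M/(N|t|)$ to each interval of $E$. This proves the claim.

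By \eqref{eq:gamma}, for all $n\geq n_0$,
\[
|\mathcal C_{N,n}|\leq4C_1\eta+4C_1C_2C_3\frac MN=\frac{\sqrt p}2+4C_1C_2C_3\frac MN .
\]
This is at most $\sqrt p$ for large $N$. Together with \eqref{eq:reduce}, it proves (4).
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[Proof of Theorem \ref{thm:mixing}]
Let $F_1,F_2,\dots$ enumerate the real and imaginary parts of the non-trivial characters of $\T^2$, and let $p_k=2^{-k}$. In the totally irrational case, enumerate $\Z^2\setminus\{0\}$ as $w_1,w_2,\dots$ and set $Z_k=\{z\in\T^2\mid\langle w_k,z\rangle\in\Z\}$. In the semi-irrational case, set $Z_k=\{z\in\T^2\mid kz=0\}$.

We construct maps $f_k=H_kg_kH_k^{-1}\in\cD$, where $g_k$ is a model of size $p_k$ and $H_k$ preserves $\lambda$. We also construct integers $n_1<n_2<\cdots$, and nested closed balls $\mathcal B_k\subset\cD$ centred at $f_k$, with positive radii tending to $0$. For each $k\geq1$, the map $f_{k+1}$ will satisfy:
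\begin{enumerate}
\item[$(a1)_k$] $\sup|\overline{F_i\circ H_{k+1}}|\leq4p_k$ for $i\leq k$;
\item[$(a2)_k$] $|\mu(F_i)|\leq4p_k$ for $i\leq k$ and every $f_{k+1}$-invariant probability measure $\mu$;
\item[$(a3)_k$] $|\int(F_i\circ f_{k+1}^n)F_j\,d\lambda|\leq14\sqrt{p_k}$ for $i,j<k$ and all $n\geq n_k$;
\item[$(a4)_k$] $\rho_\lambda(f_{k+1})\notin Z_k$.
\end{enumerate}
Every $f\in\mathcal B_{k+1}$ will satisfy:
\begin{enumerate}
\item[$(b1)_k$] $|\mu(F_i)|<5p_k$ for $i\leq k$ and every $f$-invariant probability measure $\mu$;
\item[$(b2)_k$] $|\int(F_i\circ f^n)F_j\,d\lambda|<15\sqrt{p_k}$ for $i,j<k$ and $n_k\leq n\leq n_{k+1}$;
\item[$(b3)_k$] $\rho_\lambda(f)\notin Z_k$, and $\nt{r_k\rho_\lambda(f)}<\vartheta(r_k)$ for some integer $r_k\geq k$.
\end{enumerate}

To start, let $H_1=\Id$ and let $g_1$ be a model of size $1/2$ in the interior of the given neighbourhood. It is obtained by choosing $(\alpha,\beta)$ rational and close to the given translation vector, then $q$ and $\psi$, and finally $m$ small. Suppose that $f_k$ has been constructed, and that it lies in the interior of $\mathcal B_{k-1}$ if $k\geq2$. We make the next choices in the following order.

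\emph{The slope $b_k$.} In the totally irrational case, choose $b_k\in\Q$ with $\langle w_k,[H_k](b_k,1)\rangle\neq0$. In the semi-irrational case, choose $b_k\in\Q$ so that $[H_k](b_k,1)$ is vertical. This is possible as long as $[H_k](1,0)$ is not vertical, which is true for $k=1$ and will be checked below for $k+1$.

\emph{The time $n_k$.} Apply Proposition \ref{prop:step} to $g_k$, $b_k$ and $\cF=\{F_i\circ H_k\mid i\leq k\}$. Let $n_k$ be larger than the resulting $n_0$ and than the previous times.

\emph{The ball $\mathcal B_k$.} Take a closed ball centred at $f_k$, of radius less than $2^{-k}$, contained in $\mathcal B_{k-1}$ (in the given neighbourhood if $k=1$). For $k\geq2$, properties $(b1)_{k-1}$--$(b3)_{k-1}$ hold if the radius is small enough. Indeed, $(b1)_{k-1}$ follows from $(a2)_{k-1}$, since limits of invariant measures are invariant under the limit map. Property $(b2)_{k-1}$ follows from $(a3)_{k-1}$, since it involves finitely many iterates. For $(b3)_{k-1}$, use $(a4)_{k-1}$ and take for $r_{k-1}$ a large multiple of the denominators of the rational vector $\rho_\lambda(f_k)$.

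\emph{The map $f_{k+1}$.} For large $N$, set $H_{k+1}=H_kh_N$ and $g_{k+1}=g_N'$. Then $f_{k+1}=H_k\hat g_NH_k^{-1}$ lies in the interior of $\mathcal B_k$. Items (2) and (3) of Proposition \ref{prop:step} give $(a1)_k$ and $(a2)_k$. Item (4) and $(a1)_{k-1}$ give $(a3)_k$, because $4p_{k-1}+6\sqrt{p_k}\leq14\sqrt{p_k}$; for $k=1$ there is nothing to prove. By item (1),
\[
\rho_\lambda(f_{k+1})=\rho_\lambda(f_k)+\eps\,[H_k](b_k,1),
\]
where $\eps\neq0$ is arbitrarily small. By the choice of $b_k$, this gives $(a4)_k$. In the semi-irrational case, the first coordinate of $\rho_\lambda$ is unchanged. Also, the vector
\[
[H_{k+1}](1,0)=[H_k](b_k,1)+(N-b_k)[H_k](1,0)
\]
is not vertical. This completes the induction.

Let $f$ be the common point of the balls $\mathcal B_k$. By $(b1)$, every $f$-invariant probability measure has the same Fourier coefficients as $\lambda$, so $f$ is uniquely ergodic. Since $\lambda$ has full support, $f$ is minimal. The Birkhoff averages of $\tilde f-\Id$ converge uniformly, so $f$ is a pseudo-rotation whose rotation vector $\omega$ represents $\rho_\lambda(f)$.

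The intervals $[n_k,n_{k+1}]$ cover all large integers. So $(b2)$ gives $\int(F_i\circ f^n)F_j\,d\lambda\to0$ as $n\to\infty$, for all $i,j$. The $F_i$ span a dense subspace of the functions of mean zero in $L^2(\lambda)$, hence $f$ is mixing.

Finally, by $(b3)$, $\omega$ satisfies \eqref{eq:theta} and avoids every $Z_k$. In the first case this means that $\omega$ is totally irrational. In the second case it means that $\omega\notin\Q^2$. The first coordinate of $\omega$ then agrees modulo $1$ with that of $\rho_\lambda(f_1)$, which is rational, so $\omega$ is semi-irrational.
\end{proof}

\end{document}
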